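\documentclass[reqno,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\eps{\varepsilon}
\def\Ob{\overline{\Omega}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\title[Geometric control of a non-local Schr\"odinger equation]{Internal control for the non-local Schr\"odinger equation under the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
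We study the interior controllability of the Schr\"odinger equation for the integral fractional Laplacian $(-\Delta)^s$, with zero exterior data, on a bounded domain of $\RR^N$. We prove that it is controllable from every open set satisfying the geometric control condition: in any time if $s>1/2$, and in any time larger than the geometric one if $s=1/2$. For $s=1/2$, both the condition and the time are sharp whenever rays are determined by their initial data. For $s<1/2$, controllability fails in every dimension. The boundary may be of class $C^{1,\alpha}$ for any $\alpha>0$, or even rougher. The proof shows that high frequencies travel along generalized billiard trajectories. It relies on translations and complex analysis in place of multipliers or a boundary calculus.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\RR^N$, $N\geq1$, be a bounded $C^1$ domain with outer unit normal $\nu$, and let $T>0$ and $s>0$. We are concerned with the system
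\begin{align}\label{system}
\begin{cases}
iu_t+(-\Delta)^su=a(x)F, & (x,t)\in\Omega\times(0,T),\\
u\equiv0, & (x,t)\in(\RR^N\setminus\Omega)\times(0,T),\\
u(x,0)=u_0(x), & x\in\Omega.
\end{cases}
\end{align}
Here $(-\Delta)^s$ is the Fourier multiplier $|\xi|^{2s}$ on $\RR^N$. The control $F$ acts on a non-empty, relatively open subset $\omega$ of $\Ob$, and we always assume that
\begin{align}\label{weight}
\text{either}\quad a=\chi_\omega,\qquad\text{or}\quad a\in C(\Ob;\RR)\ \text{ and }\ \omega=\{a\neq0\}.
\end{align}
We call \eqref{system} \emph{controllable in time $T$} if for each $u_0\in L^2(\Omega)$ there is $F$ such that $u(\cdot,T)=0$ and $\|F\|_{L^2(\Omega\times(0,T))}\leq C\|u_0\|_{L^2(\Omega)}$, with $C$ independent of $u_0$.

This problem was introduced by Biccari \cite{Bic}. He considered $C^{1,1}$ domains and took for $\omega$ a neighborhood of
\[
\Gamma_0=\{x\in\partial\Omega:\ x\cdot\nu(x)>0\}.
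\]
Using the Pohozaev identity of Ros-Oton and Serra \cite{RS}, he obtained controllability in any time for $s\in(1/2,1)$, and in sufficiently large time for $s=1/2$. On the interval $(-1,1)$ he allowed any $\omega$, with $T>4$ if $s=1/2$, and observed the failure of controllability for $s<1/2$. He listed as open problems the micro-local description of the solutions and the need for a minimal time when $s=1/2$. The same multiplier geometry is used in the recent work \cite{BWZ} on fractional heat and wave equations.

For local equations, the natural hypothesis is the \emph{geometric control condition} of Bardos, Lebeau and Rauch \cite{BLR}; see also \cite{BG,Leb}. The regularity of the boundary needed for the wave equation was lowered to $C^3$ by Burq \cite{Burq}, and to $C^2$ (with small $W^{2,\infty}$ perturbations) by Burq, Dehman and Le Rousseau \cite{BDLR}. Fractional Schr\"odinger equations have been treated under geometric conditions of this type when there is no boundary: on closed manifolds \cite{Mac} and in the whole space \cite{GK,MP}. There the operator is a function of the Laplacian, which is not the case in \eqref{system}. For the operator in \eqref{system} on smooth domains, billiards appear in Ivrii's two-term Weyl law \cite{Ivr}. A control result, however, has to account for every ray, including those which graze or glide along the boundary. We know of no earlier result of this kind for \eqref{system}.

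We use the notion of ray familiar from the elastic bounce problem (see \cite{BeGi,Per}).

\begin{definition}
A \emph{ray} on $[0,T]$ is a Lipschitz curve $\gamma:[0,T]\to\Ob$ such that
\begin{align}\label{ray}
|\dot\gamma|=1\ \text{ a.e.},\qquad \ddot\gamma=-\nu(\gamma)\,\kappa\ \text{ in }\mathcal D'(0,T),
\end{align}
for some Radon measure $\kappa\geq0$ on $(0,T)$ carried by $\{t:\gamma(t)\in\partial\Omega\}$. For $E\subset\Ob$ we set
\[
T_E:=\sup\{T>0:\ \text{some ray on $[0,T]$ does not meet }E\},\qquad\sup\emptyset:=0.
\]
The \emph{geometric control condition} is $T_\omega<+\infty$. We say that \emph{rays are unique} if every ray is determined by $\gamma(0)$ and $\dot\gamma(0^+)$.
\end{definition}

In a smooth domain every ray is a generalized geodesic of Melrose and Sj\"ostrand. Rays are then unique unless some line has a contact of infinite order with $\partial\Omega$ (Lemma \ref{MS}). In particular, they are unique if $\partial\Omega$ is analytic, or smooth with positive curvature.

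Our only assumption on $\Omega$, in force throughout the paper, is
\begin{align}\label{H}
\lim_{r\to0}\ \varpi(r)\log\log\frac1r=0,\qquad\text{where }\ \varpi(r):=\sup_{x,y\in\partial\Omega,\ |x-y|\leq r}|\nu(x)-\nu(y)|.
\end{align}
It holds for all $C^{1,\alpha}$ domains, $\alpha>0$, and for all $C^{1,\mathrm{Dini}}$ domains. Our main results are the following.

\begin{theorem}\label{main}
Assume that $T_\omega<+\infty$.
\begin{enumerate}
\item[(i)] If $s>1/2$, then \eqref{system} is controllable in any time $T>0$.
\item[(ii)] If $s=1/2$, then \eqref{system} is controllable in any time $T>T_\omega$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[(i)] If $s<1/2$ and \eqref{system} is controllable in some time, then $|a|\geq c>0$ a.e. in $\Omega$.
\item[(ii)] If $s=1/2$ and \eqref{system} is controllable in time $T$, then $T$ exceeds the length of every closed segment contained in $\Omega\setminus\overline\omega$.
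\item[(iii)] Let $s=1/2$ and assume that rays are unique. If $a$ is continuous, then \eqref{system} is controllable in time $T$ if and only if $T>T_\omega$. If $a=\chi_\omega$, it is not controllable in any time $T<T_{\overline\omega}$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} contains the main theorem of \cite{Bic}, with an explicit time. Indeed, along a ray which avoids $\Gamma_0$ we have $d(\gamma\cdot\dot\gamma)=dt-(\gamma\cdot\nu)\kappa\geq dt$. Hence
\[
T_\omega\leq2\max_{x\in\Ob}|x|\qquad\text{whenever }\ \Gamma_0\subset\omega.
\]
It also covers much smaller sets. In the unit disc, the conservation of $\gamma\wedge\dot\gamma$ shows that any neighborhood of one closed radius has $T_\omega<+\infty$, whereas $\Gamma_0$ contains a half-circle for every choice of the origin. Finally, if $s=1/2$, $\Omega=(-1,1)$ and $\omega=(\alpha,\beta)\Subset\Omega$, the minimal control time is exactly $2\max\{1+\alpha,1-\beta\}$.

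Both theorems follow from a propagation result, Theorem \ref{prop}: at high frequency, the density $|u|^2$ is an average of point masses moving along rays. The difficulty is that the zero extension of $u$ solves the equation in $\RR^N$ only up to an unknown reaction $g$, which is spread over the whole exterior of $\Omega$. We never compute $g$. We study instead its correlation $b(z)$ with the translate of $u$ by $z$ wavelengths, and use three facts.
\begin{itemize}
\item The function $b$ vanishes when the translation pushes $u$ into $\Omega$.
\item The Fourier transform of $-(\Delta_z+1)b$ is asymptotically non-negative, because $|\xi|^{2s}-1$ and $|\xi|^2-1$ have the same sign.
\item The difference $b(z)-\overline{b(-z)}$ measures the failure of free transport.
\end{itemize}
These facts determine the form of $b$ in the limit. They lead, for every $s\geq1/2$, to the transport equation found by G\'erard and Leichtnam \cite{GL} for the Dirichlet Laplacian (see also \cite{BDLR,BG}). Inward translations have been used before, for elliptic regularity, by Savar\'e \cite{Sav} and by Borthagaray and Nochetto \cite{BN}.

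Section \ref{sec:prel} collects preliminary material on the operator, on semiclassical measures and on rays. The propagation result is proved in Section \ref{sec:prop}. In Section \ref{sec:obs} we deduce Theorems \ref{main} and \ref{sharp}, with consequences for the wave and fractional heat equations. Section \ref{sec:open} describes what remains open.

\section{Fractional Laplace operator, semiclassical measures and rays}\label{sec:prel}

\subsection{The Dirichlet problem and well-posedness}

Functions on $\Omega$ are extended by zero. We write $\|\cdot\|$ for the norm of $L^2(\RR^N)$ and $\jp{\cdot,\cdot}$ for its scalar product, linear in the first argument and extended to Sobolev dualities.

Let $\A$ be the self-adjoint operator on $L^2(\Omega)$ given by the form $\|(-\Delta)^{s/2}u\|^2$ on the closure of $C_c^\infty(\Omega)$ in $H^s(\RR^N)$. It is positive, has compact resolvent, and $\A u=((-\Delta)^su)|_\Omega$ on its domain $\mathcal D(\A)\supset C_c^\infty(\Omega)$. We set
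\[
\B:=\A^{1/(2s)},
\]
so that $\B=\A$ if $s=1/2$. By Stone's theorem, \eqref{system} is well posed in $L^2(\Omega)$. By duality (see \cite{TW}), it is controllable in time $T$ if and only if
\begin{align}\label{obs}
\|v\|^2\leq C\int_0^T\|a\,e^{-it\A}v\|^2\,dt\qquad\text{for all }v\in L^2(\Omega).
\end{align}
The sign in the exponent is immaterial, since $\A$ commutes with complex conjugation.

\begin{lemma}\label{ucp}
No eigenfunction of $\A$ vanishes on a non-empty open subset of $\Omega$.
\end{lemma}

\begin{proof}
If $s$ is an integer, eigenfunctions are analytic in the connected set $\Omega$. Otherwise write $s=j+\sigma$, with $j$ an integer and $0<\sigma<1$. By \cite[Theorem 1.2]{GSU}, if $w\in H^r(\RR^N)$ for some $r\in\RR$ and $w=(-\Delta)^\sigma w=0$ on a non-empty open set, then $w=0$. If $\A\phi=\lambda\phi$ and $\phi$ vanishes on an open subset of $\Omega$, this applies to $w=(-\Delta)^j\phi$. Hence $\phi=0$.
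\end{proof}

\subsection{Semiclassical measures}

In this subsection $s\geq1/2$ and $0<h\leq1$. We put $D=-i\nabla$, $\jp\xi=(1+|\xi|^2)^{1/2}$ and
\[
\|w\|_\sigma:=\|\jp{hD}^\sigma w\|,\qquad \tau_zw:=e^{iz\cdot hD}w=w(\cdot+hz),\qquad p(\xi):=\frac{|\xi|^{2s}-1}{2s},\qquad Q(\xi):=\frac{|\xi|^2-1}{p(\xi)}.
\]
The function $Q$ is continuous, \emph{positive}, and comparable to $\jp\xi^{2-2s}$. For $\chi\in C_c^\infty(\RR_t\times\RR^N_x)$ let
\[
[\chi]:=\sup_t\int\jp\eta^{s+1}|\widehat\chi(t,\eta)|\,d\eta,
\]
where the Fourier transform is taken in $x$. For each $t$ we have
\begin{align}\label{comm}
\|\chi w\|_{\pm s}\leq C[\chi]\|w\|_{\pm s},\qquad \|[p(hD),\chi]w\|_{-s}\leq Ch[\chi]\|w\|_s,\qquad \|[\jp{hD}^{-s},\chi]w\|\leq Ch[\chi]\|w\|_{-s}.
\end{align}
To see this, write $\chi$ as a superposition of exponentials and use $\psi(hD)e^{i\eta\cdot x}=e^{i\eta\cdot x}\psi(hD+h\eta)$, together with $\jp{\xi+h\eta}^{\pm s}\leq C\jp\eta^s\jp\xi^{\pm s}$ and
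\[
|p(\xi+h\eta)-p(\xi)|\leq Ch\jp\eta^{s+1}\jp\xi^s\jp{\xi+h\eta}^s,\qquad |\jp{\xi+h\eta}^{-s}-\jp\xi^{-s}|\leq Ch\jp\eta^{s+1}\jp\xi^{-s}.
\]
The estimate for $p$ uses $2s\geq1$. In the same way, by dominated convergence, for $\psi\in C_c^\infty(\RR^N\setminus\{0\})$,
\begin{align}\label{comm2}
\big\|h^{-1}[p(hD),\chi]\psi(hD)w+i\nabla_x\chi\cdot(\psi\nabla p)(hD)w\big\|_{-s}=o(1)\|w\|\qquad\text{as }h\to0.
\end{align}

We recall the existence of semiclassical measures (see \cite{GL} and \cite[Chapter 5]{Zw}). If $(w_h)$ is bounded in $L^2(\RR^N)$ and $h\to0$, there are a subsequence and a finite measure $\mu\geq0$ on $\RR^N_x\times\RR^N_\xi$ such that
\[
\jp{\psi(hD)\chi_1w_h,\chi_2w_h}\to\int\chi_1(x)\chi_2(x)\psi(\xi)\,d\mu
\]
for all real $\chi_1,\chi_2\in C_c^\infty$ and all continuous $\psi$ vanishing at infinity. The order of the factors is irrelevant, since $[\psi(hD),\chi_i]\to0$ in norm. The same holds for families bounded in $L^\infty(\RR;L^2(\RR^N))$, with $\chi_i=\chi_i(t,x)$ and the left-hand side integrated in $t$. The measure then lives on $\RR^{1+2N}$ and gives mass at most $C|I|$ to $\{t\in I\}$.

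\subsection{Rays}

We fix a smooth vector field $X$ on $\RR^N$ with $X\cdot\nu\geq1$ on $\partial\Omega$. Along a ray on $[0,T]$,
\[
d\big(X(\gamma)\cdot\dot\gamma\big)=(DX(\gamma)\dot\gamma)\cdot\dot\gamma\,dt-(X\cdot\nu)(\gamma)\,\kappa,
\]
so $\kappa((0,T))\leq C(1+T)$. Thus $\dot\gamma$ has bounded variation and $\dot\gamma(0^+)$ is a well-defined unit vector. We call a pair $(x_0,\xi_0)\in\Ob\times\mathbb S^{N-1}$ \emph{inward} if $x_0\in\Omega$, or if $x_0\in\partial\Omega$ and $\xi_0\cdot\nu(x_0)\leq0$. The initial data of a ray form an inward pair.

\begin{lemma}\label{compact}
The set $\mathcal R_T$ of rays on $[0,T]$ is compact in $C([0,T];\RR^N)$. Moreover, if $\gamma_j\to\gamma$ in $\mathcal R_T$, $\dot\gamma_j(0^+)=\xi_0$ for all $j$, and $(\gamma(0),\xi_0)$ is inward, then $\dot\gamma(0^+)=\xi_0$.
\end{lemma}

\begin{proof}
Given rays $\gamma_j$, we may assume that $\gamma_j\to\gamma$ uniformly, $\dot\gamma_j(0^+)\to\xi_0$, and $\kappa_j\rightharpoonup\kappa$ as measures on $[0,T]$. Then $\kappa$ is carried by $\{\gamma\in\partial\Omega\}$. Since $\nu$ is continuous,
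\[
\dot\gamma_j(t)\to\xi_0-\int_{[0,t]}\nu(\gamma)\,d\kappa\qquad\text{for a.e. }t.
\]
The limit is $\dot\gamma(t)$, so $\gamma$ is a ray. Also $\dot\gamma(0^+)=\xi_0-\kappa(\{0\})\nu(\gamma(0))$. For an inward pair, this is a unit vector only if $\kappa(\{0\})=0$.
\end{proof}

The next lemma serves only to relate our definitions to the classical ones.

\begin{lemma}\label{MS}
If $\partial\Omega$ is smooth, every ray is a generalized geodesic in the sense of \cite{MS}, \cite[Section 24.3]{Hor}. If, in addition, no line has a contact of infinite order with $\partial\Omega$, then rays are unique.
\end{lemma}

\begin{proof}
Let $\delta$ be the distance to $\partial\Omega$, let $y=\delta(\gamma)$, and suppose $y(t_0)=0$. Near $t_0$ we have $\ddot y=q+\kappa$, where $q=D^2\delta(\gamma)(\dot\gamma,\dot\gamma)$. The jumps of $\dot\gamma$ are normal and preserve its length, so they are specular reflections. Since $D^2\delta\,\nabla\delta=0$, the function $q$ is continuous.

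If $\dot y(t_0^+)\neq0$, then $t_0$ is an isolated transversal reflection. Suppose that $\dot y(t_0)=0$. If $q(t_0)>0$, then $y$ is strictly convex near $t_0$, so $\kappa=0$ there and $\gamma$ is straight. Let $q(t_0)\leq0$. Since $\dot y(t^+)+\dot y(t^-)=0$ on $\supp\kappa$ and $y\geq0$,
\[
\dot y(t)^2=2\int_{t_0}^tq\,\dot y\leq2\int_{t_0}^t(q-q(t_0))\,\dot y.
\]
Hence $\dot y(t)=o(t-t_0)$. So $\kappa$ has density $-q(t_0)$ at $t_0$, and $\dot\gamma$ is differentiable at $t_0$ with derivative $q(t_0)\nu$. This is the acceleration of a geodesic of $\partial\Omega$. These three laws (one-sided at an endpoint) define generalized geodesics. Their uniqueness in the absence of contacts of infinite order is proved in \cite{MS} and \cite[Section 24.3]{Hor}.
\end{proof}

\section{Propagation of high frequencies}\label{sec:prop}

This section is devoted to the following result.

\begin{theorem}\label{prop}
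Let $s\geq1/2$ and $T,K>0$. Let $h\to0$ along a sequence, and let $v_h\in\mathcal D(\A)$ satisfy
\begin{align}\label{quasi}
\|v_h\|=1,\qquad\|(h^{2s}\A-1)v_h\|\leq Kh.
\end{align}
Then there are a subsequence and a probability measure $\Pi$ on $\mathcal R_T$ such that, for all $\phi\in C([0,T]\times\Ob)$,
\begin{align}\label{super}
\int_0^T\!\!\int_\Omega\phi\,|e^{-it\B}v_h|^2\,dxdt\ \longrightarrow\ \int_{\mathcal R_T}\int_0^T\phi(t,\gamma(t))\,dt\,d\Pi(\gamma).
\end{align}
If the semiclassical measure of $(v_h)$ is carried by $\Omega\times\RR^N$, it is the law of $(\gamma(0),\dot\gamma(0^+))$ under $\Pi$.
\end{theorem}

Let $\mathcal P:=(h^{2s}\A-1)/(2sh)$ and $u(t):=e^{-it\mathcal P}v_h$. We have $\B-h^{-1}=m_h(\mathcal P)$, where
\[
m_h(\lambda)=h^{-1}\big((1+2sh\lambda)^{1/(2s)}-1\big)\to\lambda
\]
locally uniformly. Since $\|\mathcal Pv_h\|\leq K$, it follows that $\|e^{it/h}e^{-it\B}v_h-u(t)\|\to0$ uniformly on $[0,T]$. It is therefore enough to study $u$. Define $g$ by
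\begin{align}\label{eq}
p(hD)u=ih\,\partial_tu+g\qquad\text{in }\RR\times\RR^N.
\end{align}
For all $t$ we have
\[
\|u\|_s+\|\partial_tu\|\leq C,\qquad\supp u(t)\subset\Ob,\qquad g(t)\in H^{-s}(\RR^N),\qquad g(t)=0\text{ in }\Omega.
\]

Let $n$ be a unit vector and $0<\eps\leq1/2$. An \emph{$(n,\eps)$-cutoff} is a real function $\chi\in C_c^\infty(\RR\times U)$, where $U$ is an open ball such that $|\nu-n|\leq\eps$ on $U\cap\partial\Omega$. Given $\eps$, every point lies in such a ball for some $n$. Once $n$ is fixed, we write $z=z'+z_Nn$ with $z'\perp n$. Note that $z_N>2\eps|z'|$ implies $z_N>\eps|z|$. For such a cutoff we put $w:=\chi u$, so that, by \eqref{comm},
\begin{align}\label{loc}
p(hD)w=hf+\chi g,\qquad f:=i\chi\partial_tu+h^{-1}[p(hD),\chi]u,\qquad\|w\|_s+\|f\|_{-s}\leq C[\chi].
\end{align}
Our main object is the correlation
\[
\beta_h(t,z):=h^{-1}\jp{\tau_zw(t),\chi g(t)},\qquad z\in\RR^N.
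\]

\subsection{An estimate of the exterior reaction}

The following proposition replaces the Pohozaev identity. For $s=1$, its first estimate corresponds to the usual $L^2$ bound on the normal derivative.

\begin{proposition}\label{hidden}
There is $\eps_0\in(0,1/2]$ such that, for every $(n,\eps)$-cutoff with $\eps\leq\eps_0$ and all $t,z$,
\begin{align}\label{bounds}
\|p(hD)w\|_{-s}^2\leq Ch[\chi]^2,\qquad|\beta_h(t,z)|\leq C[\chi]^2e^{4\eps|z'|},\qquad\beta_h(t,z)=0\ \text{ if }z_N>\eps|z|.
\end{align}
The constant $C$ depends only on $N$, $s$ and $K$.
\end{proposition}

\begin{proof}
We fix $t$.

\emph{Step 1.} Let $z_N>\eps|z|$ and $y\in\supp(\chi\tau_zw)$. Then $y\in U$ and $x:=y+hz\in U\cap\Ob$. The segment from $x$ to $y$ lies in $U$ and has direction $-z$. At each of its points on $\partial\Omega$ we have $-z\cdot\nu<0$, so it can only enter $\Omega$. Hence $y\in\Omega$. Thus $\chi\tau_zw\in H^s(\RR^N)$ has compact support in $\Omega$, where $g=0$, and $\beta_h(t,z)=0$.

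\emph{Step 2.} Let $\sigma\geq0$ be the measure defined by $\int\psi\,d\sigma=h^{-1}\jp{\psi(hD)w,w}$. Set
\[
W(z):=\int e^{iz\cdot\xi}p(\xi)\,d\sigma=\beta_h(t,z)+\jp{\tau_zw,f},\qquad G:=\int p^2\jp\xi^{-2s}d\sigma=h^{-1}\|p(hD)w\|_{-s}^2<+\infty.
\]
By \eqref{loc}, $|\jp{\tau_zw,f}|\leq M:=C[\chi]^2$. The function $W$ is continuous and $W(-z)=\overline{W(z)}$. So Step 1 gives
\begin{align}\label{cone}
|W(z)|\leq M\qquad\text{if }|z_N|\geq2\eps|z'|.
\end{align}
Split $W=W_1+W_2$ according to whether $|\xi|\leq2$ or $|\xi|>2$. Then $|W_2|\leq CG$. Fix $z'\neq0$ and let $L=2\eps|z'|$. The function $\zeta\mapsto W_1(z'+\zeta n)$ is entire and $O(e^{2|\Im\zeta|})$. It is bounded by $M+CG$ on $S=\{\zeta\in\RR:|\zeta|\geq L\}$. On $\CC\setminus S$ the principal root satisfies $\Re\sqrt{L^2-\zeta^2}\geq|\Im\zeta|$, so
\[
W_1(z'+\zeta n)\exp\big(-2\sqrt{L^2-\zeta^2}\,\big)
\]
is holomorphic and bounded there. By the Phragm\'en--Lindel\"of principle, it is bounded by $M+CG$. Taking $\zeta\in(-L,L)$, we conclude that
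\begin{align}\label{allz}
|W(z)|\leq C(M+G)e^{4\eps|z'|}\qquad\text{for all }z\in\RR^N.
\end{align}

\emph{Step 3.} We have $(1-e^{1-|\xi|^2})\,p(\xi)\geq c\,p(\xi)^2\jp\xi^{-2s}$. Using \eqref{cone} where it applies and \eqref{allz} on the thin set $\{|z_N|<2\eps|z'|\}$, we get
\[
cG\leq W(0)-\frac{e}{(4\pi)^{N/2}}\int e^{-|z|^2/4}W(z)\,dz\leq CM+C\eps(M+G).
\]
For $\eps_0$ small this gives $G\leq CM$. The bound on $\beta_h$ now follows from \eqref{allz}.
\end{proof}

From now on, all cutoffs have $\eps\leq\eps_0$. Fix $\psi_0\in C_c^\infty(\RR^N\setminus\{0\})$ equal to $1$ near $\mathbb S^{N-1}$. A partition of unity and \eqref{bounds} give $\|p(hD)u\|_{-s}\leq Ch^{1/2}$. Hence, uniformly in $t$,
\begin{align}\label{global}
\|g\|_{-s}+\|(1-\psi_0(hD))u\|_s\leq Ch^{1/2}.
\end{align}

\subsection{The boundary measure}

Since $\|\partial_tu\|\leq C$, we can extract a subsequence along which $u(t)$ has a semiclassical measure $\mu_t$ for every $t$, depending weakly continuously on $t$. By \eqref{global}, $\mu_t$ is a probability measure on $\Ob\times\mathbb S^{N-1}$. We write $\mu=\mu_t\,dt$.

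By \eqref{global} again, we may assume that $h^{-1/2}\jp{hD}^{-s}g$ has a measure on $\RR^{1+2N}$. Let $\Lambda\geq0$ be the product of this measure with $Q\jp\xi^{2s}$. In view of \eqref{comm}, for all Schwartz functions $\psi$ and intervals $I$,
\begin{align}\label{Lambda}
h^{-1}\int\jp{(Q\psi)(hD)\chi g,\chi g}\,dt\to\int\chi^2\psi\,d\Lambda,\qquad\int_{\{t\in I\}}\jp\xi^{-2}d\Lambda\leq C|I|.
\end{align}
For each cutoff $\chi$, let $b_\chi$ be a weak-$*$ limit point in $L^\infty_{loc}(\RR^N)$ of $\int\beta_h(t,\cdot)\,dt$. If $\chi$ is supported in $\{t\in I\}$, then
\begin{align}\label{b}
|b_\chi(z)|\leq C|I|[\chi]^2e^{4\eps|z'|},\qquad b_\chi(z)=0\ \text{ if }z_N>\eps|z|.
\end{align}

\begin{lemma}
For $\Psi\in C_c^\infty(\RR^N)$ let $\check\Psi(\xi)=\int e^{iz\cdot\xi}\Psi(z)\,dz$. Then
\begin{align}
-\int b_\chi\,(\Delta+1)\Psi\,dz&=\int\chi^2\,\check\Psi\,d\Lambda,\label{id1}\\
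b_\chi(z)-\overline{b_\chi(-z)}&=-i\int e^{iz\cdot\xi}\,(\partial_t+\xi\cdot\nabla_x)(\chi^2)\,d\mu\qquad\text{for a.e. }z.\label{id2}
\end{align}
\end{lemma}

\begin{proof}
Since $|\xi|^2-1=Qp$, we obtain from \eqref{loc}
\[
-\int\beta_h\,(\Delta+1)\Psi\,dz=h^{-1}\jp{(Q\check\Psi)(hD)(\chi g+hf),\chi g}.
\]
The contribution of $f$ is $O(h^{1/2})$ by \eqref{global}, so \eqref{id1} follows from \eqref{Lambda}.

The symmetry of $W$ gives
\[
\beta_h(t,z)-\overline{\beta_h(t,-z)}=\jp{\tau_zf,w}-\jp{\tau_zw,f},
\]
which is bounded uniformly in $t,z,h$. By \eqref{comm}, \eqref{comm2} and \eqref{global},
\[
\|f-i\partial_tw+i\widetilde w\|_{-s}\to0,\qquad\text{where }\ \widetilde w:=(\partial_t\chi)u+\nabla_x\chi\cdot(\psi_0\nabla p)(hD)u.
\]
The difference above therefore equals $i\partial_t\jp{\tau_zw,w}-i\jp{\tau_z\widetilde w,w}-i\jp{\tau_zw,\widetilde w}+o(1)$. We integrate in $t$ and let $h\to0$. Since $\nabla p(\xi)=\xi$ on $\mathbb S^{N-1}$, we get \eqref{id2}.
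\end{proof}

The reaction $g$ is not supported on $\partial\Omega$. Nevertheless, the positivity of $\Lambda$ forces it to have the form that a single layer would produce.

\begin{lemma}\label{layer}
There is a measure $\varrho\geq0$ on $\{(t,x,\xi):x\in\partial\Omega,\ \xi\cdot\nu(x)=0\}$, with $\int_{\{t\in I\}}\jp\xi^{-1}d\varrho\leq C|I|$, such that for all cutoffs $\chi$ and all $\Psi\in C_c^\infty(\RR^N)$
\begin{align}\label{id3}
-\int b_\chi\,(\Delta+1)\Psi\,dz=\int\chi^2(t,x)\left(\int_{\nu(x)^\perp}e^{iz\cdot\xi}\,\Psi(z)\,dS(z)\right)d\varrho(t,x,\xi).
\end{align}
\end{lemma}

\begin{proof}
If the ball $U$ does not meet $\partial\Omega$, then $\chi u=0$ or $\chi g=0$, so $b_\chi=0$. By \eqref{id1}, $\Lambda$ is carried by $\{x\in\partial\Omega\}$. Disintegrate $\Lambda$ into measures $\Lambda_{t,x}(d\xi)$ with respect to the $(t,x)$-marginal of $\jp\xi^{-2}\Lambda$, so that $\int\jp\xi^{-2}d\Lambda_{t,x}=1$.

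Fix $\Psi$, and let $x_0\in\partial\Omega$ be such that $z\cdot\nu(x_0)>0$ on $\supp\Psi$. By \eqref{b} and \eqref{id1}, $\int\chi^2\check\Psi\,d\Lambda=0$ for all real $\chi$ supported close enough to $\RR\times\{x_0\}$. Hence $\int\check\Psi\,d\Lambda_{t,x}=0$ for almost every $(t,x)$ such that $z\cdot\nu(x)>0$ on $\supp\Psi$.

Let $\Psi$ run over a countable dense set of test functions in each rational ball. We find that, for almost every $(t,x)$, the distribution $\int e^{iz\cdot\xi}d\Lambda_{t,x}$ vanishes for $z\cdot\nu(x)>0$. As $\Lambda_{t,x}$ is real, it also vanishes for $z\cdot\nu(x)<0$.

Fix such a point, and write the frequency as $\eta+\tau\nu$ with $\eta\perp\nu=\nu(x)$. For $0\leq\theta\in C_c^\infty(\nu^\perp)$, the $\tau$-marginal of $\theta(\eta)\Lambda_{t,x}$ has Fourier transform supported at the origin. Its density is thus a non-negative polynomial. This polynomial is integrable against $\jp\tau^{-2}$, so it is constant.

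Therefore $\Lambda=\varrho\otimes d\tau/(2\pi)$ for some $\varrho\geq0$. The bound on $\varrho$ follows from \eqref{Lambda}, and \eqref{id3} follows from \eqref{id1} by Fourier inversion in $\tau$.
\end{proof}

\subsection{Absence of evanescent waves}

This is the only place where we use \eqref{H} rather than the mere continuity of $\nu$. The argument is in the spirit of Levinson's log-log theorem \cite{Lev}.

\begin{proposition}\label{elliptic}
The measure $\varrho$ is carried by $\{|\xi|\leq1\}$.
\end{proposition}

\begin{proof}
We may assume $N\geq2$. Fix a real $\theta\in C_c^\infty(\RR)$ and set
\[
\Phi(\zeta):=\int\frac{\theta(t)^2\,e^{-|\xi|^2}}{|\xi|^2-1+\zeta^2}\,d\varrho,\qquad\Im\zeta>0,\ \Re\zeta\neq0.
\]
This is the Stieltjes transform, at the point $-\zeta^2$, of the image of $\theta^2e^{-|\xi|^2}\varrho$ under $|\xi|^2-1$. By the Stieltjes inversion formula, it suffices to show that $\Phi$ extends holomorphically across the positive imaginary axis. We fix $L>2$ and work in the rectangle
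\[
R=\{|\Re\zeta|\leq1,\ 1/L\leq\Im\zeta\leq L\}.
\]
Constants may depend on $L$ and $\theta$.

\emph{Step 1: holomorphic approximations.} Let $r$ be small and $\eps=\varpi(r)$. Rescaling a periodic quadratic partition of unity and multiplying by $\theta(t)$, we obtain points $x_j\in\partial\Omega$ and $(\nu(x_j),\eps)$-cutoffs $\chi_j$, supported in $\RR\times B(x_j,r)$, such that
\[
\sum_j\chi_j^2=\theta^2\ \text{ on }\RR\times\partial\Omega,\qquad\sum_j[\chi_j]^2\leq Cr^{-N-2s-2}.
\]
Let $\mathcal G(z')=(4\pi)^{-(N-1)/2}e^{-|z'|^2/4}$ and
\[
\Phi_r(\zeta):=\sum_j\int b_{\chi_j}(z)\,e^{-i\zeta z_N}\,\mathcal G(z')\,dz,
\]
where in the $j$-th term $z$ is decomposed with respect to $n=\nu(x_j)$. By \eqref{b}, $\Phi_r$ is holomorphic in the upper half-plane and
\begin{align}\label{crude}
|\Phi_r|\leq Cr^{-N-2s-2}\qquad\text{on }R.
\end{align}

\emph{Step 2: estimates off the axis.} Let $\zeta\in R$ with $\delta:=|\Re\zeta|>0$, and let
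\[
F_\zeta(\eta):=\frac{e^{-\eta\cdot\eta}}{\eta\cdot\eta-1+\zeta^2},\qquad\eta\in\CC^{N-1}.
\]
For real $\eta$ the denominator has modulus at least $c\delta\jp\eta^2$. Hence there is $c_1>0$ such that $F_\zeta$ is holomorphic and bounded by $C\delta^{-1}e^{-|\Re\eta|^2}$ for $|\Im\eta|\leq c_1\delta$. Shifting contours, we see that in the interior of this tube
\[
F_\zeta(\eta)=\int e^{iz'\cdot\eta}E(z')\,dz',
\]
where $E$ and its derivatives are $O(e^{-c_1\delta|z'|})$. The function $\Psi(z)=e^{-i\zeta z_N}E(z')$ satisfies
\[
-(\Delta+1)\Psi=e^{-i\zeta z_N}\mathcal G(z').
\]

Assume that $\delta\geq d:=(5+2L)\eps/c_1$. Then $\Psi$ and its derivatives decay exponentially on $\{z_N\leq2\eps|z'|\}$, even after multiplication by $e^{4\eps|z'|}$. This set contains the support of $b_{\chi_j}$. It also contains $\nu(x)^\perp$ for $x\in B(x_j,r)\cap\partial\Omega$, because this hyperplane has the form $\{z_N=\ell\cdot z'\}$ with $|\ell|\leq2\eps$.

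So \eqref{id3} holds for this $\Psi$, by truncation and dominated convergence: for the truncated functions, the inner integrals in \eqref{id3} are uniformly $O(\jp\xi^{-1})$. For $\Psi$ itself, the inner integral equals
\[
\jp\ell\,F_\zeta\big(\xi'+(\xi_N-\zeta)\ell\big),\qquad\text{where }\xi_N=\ell\cdot\xi'.
\]
This is bounded by $C\delta^{-1}e^{-|\xi|^2/2}$. As $r\to0$ it tends to $e^{-|\xi|^2}/(|\xi|^2-1+\zeta^2)$, uniformly in $j$. Summing over $j$, we get for $\zeta\in R$
\begin{align}\label{off}
|\Phi_r(\zeta)|\leq\frac{C}{|\Re\zeta|}\quad\text{if }|\Re\zeta|\geq d,\qquad\qquad\lim_{r\to0}\Phi_r(\zeta)=\Phi(\zeta)\quad\text{if }\Re\zeta\neq0.
\end{align}

\emph{Step 3: crossing the axis.} On the thin rectangle $R\cap\{|\Re\zeta|\leq d\}$ we have
\[
\log|\Phi_r(\zeta)|\leq\log\frac Cd+C\log\frac1r\,\cos\Big(\frac{\Re\zeta}{d}\Big)\Big(e^{-(\Im\zeta-1/L)/d}+e^{-(L-\Im\zeta)/d}\Big).
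\]
Indeed, the left-hand side is subharmonic and the right-hand side is harmonic. The inequality holds on the long sides by \eqref{off} and on the short sides by \eqref{crude}.

For $2/L\leq\Im\zeta\leq L/2$, the last term is at most $C\log(1/r)\,e^{-c/\varpi(r)}$, which tends to zero by \eqref{H}. Thus, for small $r$, the bound $|\Phi_r(\zeta)|\leq C/|\Re\zeta|$ holds on the whole of $R':=R\cap\{2/L\leq\Im\zeta\leq L/2\}$.

The functions $(\zeta-2i/L)(\zeta-iL/2)\Phi_r(\zeta)$ are then uniformly bounded on $\partial R'$, hence on $R'$. By Montel's theorem and \eqref{off}, $\Phi$ extends holomorphically to the interior of $R'$. Since $L$ is arbitrary, the proof is complete.
\end{proof}

\subsection{The transport equation and the proof of Theorem \ref{prop}}

On the support of $\varrho$ we may now set $k=(1-|\xi|^2)^{1/2}$. Define a measure $m\geq0$ on $\RR\times\partial\Omega\times\{|\xi|\leq1\}$ by
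\[
\int\phi\,dm:=\frac12\int_{-1}^1\int\phi\big(t,x,\xi+\tau k\nu(x)\big)\,d\varrho\,d\tau.
\]
It gives mass at most $C|I|$ to $\{t\in I\}$.

\begin{proposition}
For all $\phi\in C_c^\infty(\RR^{1+2N})$,
\begin{align}\label{transport}
\int(\partial_t+\xi\cdot\nabla_x)\phi\,d\mu=\int\frac{\phi(t,x,\xi+k\nu)-\phi(t,x,\xi-k\nu)}{2k}\,d\varrho=\int\nu\cdot\nabla_\xi\phi\,dm.
\end{align}
Here and below, quotients are extended by continuity to $k=0$.
\end{proposition}

\begin{proof}
For a cutoff $\chi$, consider
\[
b^0(z):=\int\chi^2\,e^{iz\cdot\xi}\,\frac{\sin(k\,z\cdot\nu)}{k}\,\mathbf 1_{\{z\cdot\nu<0\}}\,d\varrho.
\]
Since $-(\partial_\tau^2+k^2)\big(k^{-1}\sin(k\tau)\mathbf 1_{\{\tau<0\}}\big)=\delta_0$, the function $b^0$ satisfies \eqref{id3}. It also vanishes for $z_N>\eps|z|$. So $b_\chi-b^0$ solves the Helmholtz equation in $\RR^N$ and vanishes on an open cone. By analyticity, $b_\chi=b^0$. Therefore
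\[
b_\chi(z)-\overline{b_\chi(-z)}=\int\chi^2\,\frac{e^{iz\cdot(\xi+k\nu)}-e^{iz\cdot(\xi-k\nu)}}{2ik}\,d\varrho.
\]
Comparing with \eqref{id2}, we obtain the first equality in \eqref{transport} for $\phi=\chi^2e^{iz\cdot\xi}$, for almost every $z$ and then for all $z$ by continuity. By polarization and a partition of unity, $\chi^2$ may be replaced by any test function of $(t,x)$. The general case follows by expanding in a Fourier series in $\xi$, since only $|\xi|\leq1$ matters. The second equality follows from the definition of $m$.
\end{proof}

To pass from \eqref{transport} to rays we use Smirnov's decomposition theorem (\cite[Theorem C]{Smi}; see also \cite{PS}), in the following form.

\begin{theorem}[Smirnov]\label{smirnov}
Let $J$ be a compactly supported $\RR^d$-valued measure on $\RR^d$ such that
\[
\int\nabla\phi\cdot dJ=\int\phi\,d\mu^+-\int\phi\,d\mu^-\qquad\text{for all }\phi\in C^\infty(\RR^d),
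\]
where $\mu^\pm$ are mutually singular probability measures. Assume that no non-zero measure $\vartheta J$, with $\vartheta$ a Borel function with values in $[0,1]$, is divergence free. Then there is a probability measure $\widetilde\Pi$ on rectifiable curves $c$, parametrized by arc length $r$, whose initial and final points have laws $\mu^-$ and $\mu^+$, and such that
\[
J=\int c_\#(c'\,dr)\,d\widetilde\Pi(c),\qquad|J|=\int c_\#(dr)\,d\widetilde\Pi(c).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{prop}]
Let $J$ be the restriction of $(\mu,\ \xi\mu,\ -\nu m)$ to $\{0\leq t\leq T\}\subset\RR^{1+2N}$. By \eqref{transport} and the continuity of $\mu_t$, it satisfies the first hypothesis of Theorem \ref{smirnov}, with $\mu^-=\delta_0\otimes\mu_0$ and $\mu^+=\delta_T\otimes\mu_T$. Suppose that $\vartheta J$ is divergence free. Testing with $\phi=t$ gives $\vartheta\mu=0$ on $\{0\leq t\leq T\}$. Testing with $\phi=X(x)\cdot\xi$ then gives $\vartheta m=0$ there. So Theorem \ref{smirnov} applies.

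Write $J=V|J|$, where $|V|=1$ and $V=(\alpha_1,\alpha_1\xi,-\alpha_2\nu(x))$ with $\alpha_1,\alpha_2\geq0$. We may assume that $\alpha_1=0$ unless $|\xi|=1$, and $\alpha_2=0$ unless $x\in\partial\Omega$. Since
\[
\iint V(c)\cdot c'\,dr\,d\widetilde\Pi=\int V\cdot dJ=\int d|J|=\iint dr\,d\widetilde\Pi,
\]
almost every curve $c=(t,x,\xi)$ solves $c'=V(c)$, that is,
\[
t'=\alpha_1,\qquad x'=\xi\,t',\qquad\xi'=-\alpha_2\,\nu(x).
\]
Moreover, almost every curve lies in $\supp|J|$, so that $x(r)\in\Ob$.

For such a curve, $t(r)$ is non-decreasing from $0$ to $T$ and $|x'|=t'$. Hence $x(r)=\gamma(t(r))$ for a $1$-Lipschitz curve $\gamma:[0,T]\to\Ob$ of length $T$, so $|\dot\gamma|=1$ a.e. For $\theta\in C_c^\infty(0,T)$, two integrations by parts in $r$ give
\[
\int_0^T\ddot\theta\,\gamma\,dt=-\int\dot\theta(t(r))\,t'\,\xi\,dr=-\int\theta(t(r))\,\nu(\gamma(t(r)))\,\alpha_2\,dr.
\]
Thus $\gamma$ is a ray, with $\kappa$ the image of $\alpha_2\,dr$ under $r\mapsto t(r)$.

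Let $\Pi$ be the law of $\gamma$. The first component of the decomposition of $J$ reads
\[
\int_0^T\!\!\int\phi(t,x)\,d\mu_t\,dt=\int_{\mathcal R_T}\int_0^T\phi(t,\gamma(t))\,dt\,d\Pi,
\]
which gives \eqref{super}. Finally, if $x(0)\in\Omega$, then $\xi(r)$ is constant until $x(r)$ reaches $\partial\Omega$. In that case $(\gamma(0),\dot\gamma(0^+))=(x(0),\xi(0))$, which proves the last assertion.
\end{proof}

\section{Proof of the observability inequality and of the controllability results}\label{sec:obs}

\subsection{Sufficiency of the geometric condition}

We first reduce observability to spectral windows of bounded width. The lemma below is a version of the wave packet criterion of \cite{RTTT} which keeps track of the time. Low frequencies are handled as in \cite{BLR,Har}.

\begin{lemma}\label{abstract}
Let $H$ be a self-adjoint operator with compact resolvent, and let $\mathcal C$ be a bounded operator whose kernel contains no eigenvector of $H$. Let $T_0,c_0>0$. Assume that for every $K>0$ there is $\lambda_K$ such that
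\[
\int_0^{T_0}\|\mathcal Ce^{-itH}v\|^2dt\geq c_0\|v\|^2\qquad\text{whenever }\ v=\mathbf 1_{[\lambda,\lambda+K]}(H)v\ \text{ and }\ |\lambda|\geq\lambda_K.
\]
Then for every $T>T_0$ there is $C$ such that $\|v\|^2\leq C\int_0^T\|\mathcal Ce^{-itH}v\|^2dt$ for all $v$.
\end{lemma}

\begin{proof}
Let $Y(t)=\|\mathcal Ce^{-itH}v\|^2$, and let $\mathcal F_K$ be the Fej\'er kernel, whose Fourier transform is $(1-|\tau|/K)_+$. Expanding $v$ in eigenvectors, we find
\[
\frac1K\int_\RR\|\mathcal Ce^{-itH}\mathbf 1_{[\lambda,\lambda+K]}(H)v\|^2\,d\lambda=(\mathcal F_K*Y)(t).
\]
Let $P$ be the finite rank spectral projector of $H$ on $[-\lambda_K-K,\lambda_K+K]$. If $Pv=0$, integration over $(0,T_0)$ gives
\[
c_0\|v\|^2\leq\int_0^{T_0}Y\,dt+\|\mathcal C\|^2\,\big\|\mathcal F_K*\mathbf 1_{[0,T_0]}-\mathbf 1_{[0,T_0]}\big\|_{L^1(\RR)}\|v\|^2.
\]
We fix $K$ so large that the last term is at most $c_0\|v\|^2/2$. It follows that, for all $v$,
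\begin{align}\label{weak}
\|v\|^2\leq C\int_0^{T_0}\|\mathcal Ce^{-itH}v\|^2dt+C\|Pv\|^2.
\end{align}

Suppose that the conclusion fails for some $T>T_0$. Take a weak limit of unit vectors whose observations tend to zero. By \eqref{weak}, we obtain $v$ with $Pv\neq0$ and $\mathcal Ce^{-itH}v=0$ on $(0,T)$.

Choose an eigenvalue $\lambda_*$ at which $Pv$ has a non-zero component $v_*$. Choose $\theta\in C_c^\infty(0,T-T_0)$ such that $\widehat\theta(\lambda)=\int\theta(t)e^{-it\lambda}dt$ equals $1$ at $\lambda_*$ and $0$ at the other eigenvalues of $H$ on the range of $P$. Then $v_1=\widehat\theta(H)v$ and $v_2=(H-\lambda_*)v_1$ both have zero observation on $(0,T_0)$. Since $Pv_2=0$, \eqref{weak} gives $v_2=0$. Hence $v_1=v_*$ is an eigenvector in the kernel of $\mathcal C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s\geq1/2$ and $T_0>T_\omega$. By \eqref{weight}, $a^2$ is lower semicontinuous on $\Ob$ and positive on $\omega$. Every ray on $[0,T_0]$ spends a positive time in $\omega$. So, by Lemma \ref{compact},
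\[
2c_0:=\min_{\gamma\in\mathcal R_{T_0}}\int_0^{T_0}a^2(\gamma(t))\,dt>0.
\]
Arguing by contradiction with Theorem \ref{prop}, we see that for each $K$ and all sufficiently small $h$,
\begin{align}\label{packet}
\int_0^{T_0}\|a\,e^{-it\B}v\|^2dt\geq c_0\|v\|^2\qquad\text{whenever }\ \|(h^{2s}\A-1)v\|\leq Kh\|v\|.
\end{align}
The constant $c_0$ does not depend on $K$. Taking $h=1/\lambda$, we obtain the assumption of Lemma \ref{abstract} for $H=\B$ and $\mathcal Cv=av$. With Lemma \ref{ucp}, and since $T_0>T_\omega$ is arbitrary, this gives
\begin{align}\label{obsB}
\|v\|^2\leq C\int_0^T\|a\,e^{-it\B}v\|^2dt\qquad\text{for all }T>T_\omega\text{ and }v\in L^2(\Omega).
\end{align}
For $s=1/2$ this is \eqref{obs}, and (ii) is proved.

Now let $s>1/2$, $v=\mathbf 1_{[\lambda,\lambda+K]}(\A)v$ and $h=\lambda^{-1/(2s)}\leq1$. Then
\[
\|(h^{2s}\A-1)v\|\leq Kh\|v\|,\qquad\|(\B-h^{-1})v\|\leq Kh^{2s-1}\|v\|.
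\]
Thus $\|e^{-it\B}v-e^{-it/h}v\|=o(1)\|v\|$ on $[0,T_0]$ as $\lambda\to+\infty$. For large $\lambda$, \eqref{packet} yields
\[
\|av\|^2\geq\frac{c_0}{2T_0}\|v\|^2.
\]
The same bound applies to $e^{-it\A}v$. So the assumption of Lemma \ref{abstract} holds for $H=\A$ on every time interval, however short. This proves (i).
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Let $\phi\in C_c^\infty(\Omega)$ and $v_\eta=e^{ix\cdot\eta}\phi$. Since $2s<1$, the quantity $\big||\eta+\xi|^{2s}-|\eta|^{2s}\big|$ is at most $|\xi|^{2s}$ and tends to zero as $|\eta|\to\infty$. By dominated convergence, $\|(\A-|\eta|^{2s})v_\eta\|\to0$. Applying \eqref{obs} to $v_\eta$ and passing to the limit, we get $\|\phi\|^2\leq CT\|a\phi\|^2$. As $\phi$ is arbitrary, $a^2\geq1/(CT)$ a.e.

(ii) and (iii). Let $s=1/2$ and assume \eqref{obs}. Put $a_*=a$ if $a$ is continuous, and $a_*=\chi_{\overline\omega}$ otherwise. Then $a_*^2\geq a^2$ and $a_*^2$ is upper semicontinuous. We claim that every inward pair $(x_0,\xi_0)$ is the initial datum of some ray satisfying
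\begin{align}\label{nec}
\int_0^Ta_*^2(\gamma(t))\,dt\geq1/C.
\end{align}

Let $\phi\in C_c^\infty(\Omega)$ with $\|\phi\|=1$. The functions $v_h=e^{ix\cdot\xi_0/h}\phi$ satisfy \eqref{quasi}, and their measure is $|\phi|^2dx\otimes\delta_{\xi_0}$. By \eqref{obs} and Theorem \ref{prop}, the $\Pi$-average of the left-hand side of \eqref{nec} is at least $1/C$. So \eqref{nec} holds for some ray with $\gamma(0)\in\supp\phi$ and $\dot\gamma(0^+)=\xi_0$. We let $\supp\phi$ shrink to $x_0$. The claim follows from Lemma \ref{compact} and upper semicontinuity.

Rays are straight inside $\Omega$. So the claim excludes closed segments of length $T$ in $\Omega\setminus\overline\omega$, which is (ii).

If rays are unique, \eqref{nec} holds for every ray on $[0,T]$. For $a=\chi_\omega$ this gives $T\geq T_{\overline\omega}$. For continuous $a$, every ray on $[0,T]$ meets $\omega$, so $T\geq T_\omega$. If we had $T=T_\omega$, Lemma \ref{compact} and a diagonal argument would give a ray on $[0,T]$ in the closed set $\Ob\setminus\omega$. Hence $T>T_\omega$. The converse is Theorem \ref{main}(ii).
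\end{proof}

\subsection{Wave and fractional heat equations}

We record two consequences. For the Euclidean metric, the first one extends the interior observability theorem of \cite{BLR,Burq,BDLR} to all domains satisfying \eqref{H}. The second one complements the boundary controllability result of \cite{BWZ}.

\begin{corollary}
Assume that $T_\omega<+\infty$.
\begin{enumerate}
\item[(i)] For $T>T_\omega$, the solutions of $y_{tt}-\Delta y=0$ in $\Omega$, $y|_{\partial\Omega}=0$, satisfy
\[
\|y(0)\|_{L^2(\Omega)}^2+\|y_t(0)\|_{H^{-1}(\Omega)}^2\leq C\int_0^T\|a\,y(t)\|^2dt.
\]
\item[(ii)] For $s\in(1/2,1)$, the equation $y_t+\A y=aF$ is null-controllable in $L^2(\Omega)$ in any positive time.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Take $s=1$ and write $y=e^{-it\B}v_++e^{it\B}v_-$. By \eqref{packet} and its complex conjugate, Lemma \ref{abstract} applies to $H=\B\oplus(-\B)$ and $\mathcal C(v_+,v_-)=a(v_++v_-)$.

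(ii) From \eqref{obsB} and $\|e^{-it\B}v-e^{-it\tau}v\|\leq t\|(\B-\tau)v\|$ we get $\|v\|^2\leq C\|(\B-\tau)v\|^2+C\|av\|^2$ for all $\tau>0$. Put $\lambda=\tau^{2s}$ and $\delta=1/s-1\in(0,1)$. Since $|x-1|\leq|x^{2s}-1|$ for $x\geq0$, we obtain
\[
\|v\|^2\leq C\lambda^\delta\Big(\frac1\lambda\|(\A-\lambda)v\|^2+\|av\|^2\Big),\qquad\lambda>0,\ v\in\mathcal D(\A).
\]
(For $\lambda$ below half the first eigenvalue, the first term alone suffices.) Duyckaerts and Miller \cite{DM} proved that, for a positive self-adjoint operator and a bounded observation operator, this resolvent condition with $\delta<1$ implies null-controllability of the parabolic equation in any time.
\end{proof}

\section{Conclusions and open problems}\label{sec:open}

We have shown that the high frequencies of \eqref{system} obey the laws of geometric optics up to the boundary. This gives controllability under the geometric control condition for $s\geq1/2$ and identifies the minimal time for $s=1/2$, which answers the second and third questions at the end of \cite{Bic}. The following points are not settled by our results.

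\begin{itemize}
\item \textit{Arbitrary $C^1$ domains.} Assumption \eqref{H} enters only in Step 3 of the proof of Proposition \ref{elliptic}. We do not know whether it can be dropped, even for the classical wave equation.

\item \textit{Branching and grazing rays.} When rays are not unique, the necessary condition \eqref{nec} concerns one ray for each initial datum, while Theorem \ref{main} requires all of them to meet $\omega$. The same gap is open for the wave equation \cite{BDLR}. For $a=\chi_\omega$, our results also leave undecided the times between $T_{\overline\omega}$ and $T_\omega$.

\item \textit{Trapped rays for $s>1/2$.} In this range we do not claim that the geometric control condition is necessary. For $s=1$ it is not, as the disc shows \cite{ALM}. Going further would require following the group $e^{-it\B}$ for times of order $h^{1-2s}$, whereas Theorem \ref{prop} concerns bounded times.
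\end{itemize}

\begin{thebibliography}{99}

\bibitem{ALM} N. Anantharaman, M. L\'eautaud and F. Maci\`a, \emph{Wigner measures and observability for the Schr\"odinger equation on the disk}, Invent. Math. 206 (2016), 485--599.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992), 1024--1065.

\bibitem{BeGi} V. Benci and F. Giannoni, \emph{Periodic bounce trajectories with a low number of bounce points}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 73--93.

\bibitem{Bic} U. Biccari, \emph{Internal control for a non-local Schr\"odinger equation involving the fractional Laplace operator}, arXiv:1411.7800.

\bibitem{BWZ} U. Biccari, M. Warma and E. Zuazua, \emph{Boundary observation and control for fractional heat and wave equations}, arXiv:2504.17413.

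\bibitem{BN} J. P. Borthagaray and R. H. Nochetto, \emph{Besov regularity for the Dirichlet integral fractional Laplacian in Lipschitz domains}, J. Funct. Anal. 284 (2023), 109829.

\bibitem{Burq} N. Burq, \emph{Contr\^ole de l'\'equation des ondes dans des ouverts peu r\'eguliers}, Asymptot. Anal. 14 (1997), 157--191.

\bibitem{BDLR} N. Burq, B. Dehman and J. Le Rousseau, \emph{Measure and continuous vector field at a boundary I: propagation equations and wave observability}, arXiv:2407.02255.

\bibitem{BG} N. Burq and P. G\'erard, \emph{Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes}, C. R. Acad. Sci. Paris S\'er. I 325 (1997), 749--752.

\bibitem{DM} T. Duyckaerts and L. Miller, \emph{Resolvent conditions for the control of parabolic equations}, J. Funct. Anal. 263 (2012), 3641--3673.

\bibitem{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993), 559--607.

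\bibitem{GSU} T. Ghosh, M. Salo and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020), 455--475.

\bibitem{GK} W. Green and P. Kleinhenz, \emph{Observability of Schr\"odinger equations in Euclidean space}, arXiv:2604.11695.

\bibitem{Har} A. Haraux, \emph{S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire}, J. Math. Pures Appl. 68 (1989), 457--465.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{Ivr} V. Ivrii, \emph{Spectral asymptotics for fractional Laplacians}, arXiv preprint, 2016.

\bibitem{Leb} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992), 267--291.

\bibitem{Lev} N. Levinson, \emph{Gap and density theorems}, Amer. Math. Soc., 1940.

\bibitem{Mac} F. Maci\`a, \emph{Observability results related to fractional Schr\"odinger operators}, arXiv:2012.08778.

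\bibitem{MP} J. Martin and K. Pravda-Starov, \emph{Geometric conditions for the exact controllability of fractional free and harmonic Schr\"odinger equations}, arXiv:2007.04096.

\bibitem{MS} R. B. Melrose and J. Sj\"ostrand, \emph{Singularities of boundary value problems I}, Comm. Pure Appl. Math. 31 (1978), 593--617.

\bibitem{PS} E. Paolini and E. Stepanov, \emph{Decomposition of acyclic normal currents in a metric space}, J. Funct. Anal. 263 (2012), 3358--3390.

\bibitem{Per} D. Percivale, \emph{Uniqueness in the elastic bounce problem}, J. Differential Equations 56 (1985), 206--215.

\bibitem{RTTT} K. Ramdani, T. Takahashi, G. Tenenbaum and M. Tucsnak, \emph{A spectral approach for the exact observability of infinite-dimensional systems with skew-adjoint generator}, J. Funct. Anal. 226 (2005), 193--229.

\bibitem{RS} X. Ros-Oton and J. Serra, \emph{The Pohozaev identity for the fractional Laplacian}, Arch. Ration. Mech. Anal. 213 (2014), 587--628.

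\bibitem{Sav} G. Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. 152 (1998), 176--201.

\bibitem{Smi} S. K. Smirnov, \emph{Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. 5 (1994), 841--867.

\bibitem{TW} M. Tucsnak and G. Weiss, \emph{Observation and control for operator semigroups}, Birkh\"auser, 2009.

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
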